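\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{ass}{Assumption}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\newcommand\R{\mathbb R}
\newcommand\cC{\mathcal C}
\newcommand\cG{\mathcal G}
\newcommand\cS{\mathcal S}
\newcommand\cW{\mathcal W}
\newcommand\eps{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Exponential Mixing for Anosov Actions]{Exponential Mixing and the Resonance Gap for Anosov Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider smooth Anosov actions of $\R^k$ which are not assumed to be algebraic. For a fully supported SRB measure, or any measure with a Gibbs product structure, we show that the action mixes exponentially inside the Weyl chamber if and only if it is accessible, or equivalently preserves no non-zero closed one-form. We deduce a gap for the Ruelle--Taylor resonances and an exponential error term in the equidistribution of periodic tori. This answers a question of Guedes Bonthonneau, Guillarmou and Weich.
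\end{abstract}

\maketitle

\section{Introduction}

Anosov actions of $\R^k$ are the higher rank counterpart of Anosov flows. For the classical examples, Weyl chamber flows, representation theory gives exponential decay of correlations, and this decay is a basic tool in rigidity theory~\cite{KS}. There are also non-algebraic examples, some of which have no rank one factor~\cite{Vin}. For general actions a qualitative theory is now available. Carrasco and Rodriguez Hertz constructed equilibrium states~\cite{CRH}. Guedes Bonthonneau, Guillarmou, Hilgert and Weich defined a discrete joint spectrum, the Ruelle--Taylor resonances, and related it to mixing~\cite{BGHW}. Guedes Bonthonneau, Guillarmou and Weich proved that periodic tori equidistribute towards the SRB measure~\cite{BGW}. The quantitative theory was left open. Exponential mixing and a resonance gap are proposed as goals in~\cite{BGHW}. The introduction of~\cite{BGW} asks which assumptions give a gap outside the locally symmetric setting, with a view to an exponential remainder like the one Dang and Li obtained for Weyl chamber flows~\cite{DL}.

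Much more is known when $k=1$. Dolgopyat proved exponential mixing for flows with $C^1$, jointly non-integrable foliations~\cite{D}, and Liverani for the volume of contact flows~\cite{Li}. Butterley and War required only one of the foliations to be $C^1$~\cite{BW}. Tsujii and Zhang settled the three dimensional case~\cite{TZ}. Recent preprints of Stoyanov~\cite{St} and Wu~\cite{Wu} treat all equilibrium states of contact flows, and the latter also treats ergodic frame flows.

Here we give a necessary and sufficient condition for exponential mixing in every rank and dimension, and show that it implies the gap and the exponential remainder. No contact structure, pinching or transverse regularity is assumed. We use no Markov partition. Instead we show that averaging along stable and then along unstable leaves is a smoothing operation. This yields a quadratic inequality for the norm of the Koopman operator from a strong space to a weak one, and the inequality turns mixing into exponential mixing.

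The smoothing rests on a cancellation estimate in the form of a fractal uncertainty principle, as in Dyatlov and Jin~\cite{DJ}. Describing the temporal distance by finitely many ``templates'' goes back to~\cite{TZ}. Wu's paper is the closest to ours, and three ideas used below appear there: a power lower bound on the holonomy, proved by smoothing and propagation; control of oscillation at most scales, using smoothness along plaques; and the use of jets whose order depends only on the dimension of a space of functions. Playing sparse large Fourier coefficients against non-concentration in the other variable is Khalil's strategy~\cite{Kh}. We prove all the versions that we need.

The results are stated in Section~\ref{s:res} and examples are given in Section~\ref{s:app}. Section~\ref{s:mix} reduces the main theorem to two estimates, which are proved in Sections~\ref{s:low}--\ref{s:can}. Section~\ref{s:gap} deals with resonances and periodic tori.

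\section{Results}\label{s:res}

Let $A\mapsto\tau^A$ be a locally free $C^\infty$ action of $\R^k$ on a closed connected Riemannian manifold $M$, and let $E^0$ be the tangent bundle of the orbits. We suppose that the action is \emph{Anosov}: some $f=\tau^a$ preserves a splitting $TM=E^u\oplus E^0\oplus E^s$, expanding $E^u$ and contracting $E^s$. These bundles have dimensions $d_u,d_s\ge1$. Replacing $a$ by a multiple, we assume that $Df|_{E^s}$ and $Df^{-1}|_{E^u}$ have norm at most $1/100$. The elements which expand $E^u$ and contract $E^s$ form an open convex cone $\cW$, the \emph{Weyl chamber}. A \emph{subcone} is a closed cone contained in $\cW\cup\{0\}$. The action is \emph{accessible} if any two points are joined by a path made of finitely many arcs in leaves of the strong foliations $W^u$ and $W^s$.

We use the following standard facts (see \cite{Pe} and \cite[\S1.2]{BGW}). Local strong leaves are uniformly $C^\infty$ and depend H\"older continuously on the point in every $C^K$ topology. Their holonomies are H\"older and absolutely continuous, with H\"older Jacobians. The conditional densities of a smooth volume on local strong leaves are uniformly $C^\infty$ along the leaves.

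If $x\in W^u(p)$ and $y\in W^s(p)$ are near $p$, there are a unique point $[x,y]\in W^s_{\rm loc}(x)$ and a unique small $\Delta=\Delta_p(x,y)\in\R^k$ with $\tau^\Delta[x,y]\in W^u_{\rm loc}(y)$. The map $\Psi(x,y,t)=\tau^t[x,y]$ gives bi-H\"older coordinates on a neighbourhood of $p$, the \emph{box} at $p$. Stable plaques are the level sets of $(x,t)$, and unstable plaques are the level sets of $(y,t-\Delta(x,y))$. It follows that
\begin{equation}\label{e:base}
\begin{aligned}
\Delta_{y_0}(\tau^{\Delta(x,y_0)}[x,y_0],y)&=\Delta_p(x,y)-\Delta_p(x,y_0),\\
\Delta_{x_0}(x,[x_0,y])&=\Delta_p(x,y)-\Delta_p(x_0,y).
\end{aligned}
\end{equation}
Let $\mu$ be a $\tau$-invariant probability measure.

\begin{ass}[Product structure]\label{a:G}
Each unstable leaf carries a measure $\mu^u$, and each stable leaf a measure $\mu^s$, such that the following hold uniformly on $M$.
\begin{enumerate}
\item[(i)] Leaf balls of any fixed radius have measure bounded above and away from zero.
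\item[(ii)] The Jacobians of $f$ for $\mu^u$ and $\mu^s$ are positive H\"older functions.
\item[(iii)] In each box $d\mu=\rho(x,y)\,d\mu^u(x)\,d\mu^s(y)\,dt$ with $\rho$ positive and H\"older. The holonomies $x\mapsto\tau^{\Delta(x,y)}[x,y]$ and $y\mapsto[x,y]$ have Jacobians bounded above and away from zero.
\end{enumerate}
\end{ass}

In particular $\mu$ has full support.

\begin{thm}\label{t:1}
Suppose that $\mu$ satisfies Assumption~\ref{a:G}. The following are equivalent.
\begin{enumerate}
\item[(a)] The action is accessible.
\item[(b)] The action preserves no non-zero smooth closed one-form.
\item[(c)] For every subcone $\cC$ and $\eta\in(0,1]$ there exist $C,\gamma>0$ such that, for all $A\in\cC$ and $\varphi,\psi\in C^\eta(M)$,
\[
\bigl|\mu(\varphi\circ\tau^A\cdot\psi)-\mu(\varphi)\mu(\psi)\bigr|\le Ce^{-\gamma|A|}\norm\varphi_{C^\eta}\norm\psi_{C^\eta}.
\]
\end{enumerate}
\end{thm}

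\begin{rem}
The restriction to subcones is needed. The product of two contact Anosov flows is accessible, but does not mix along the walls of $\cW$.
\end{rem}

An \emph{SRB measure} is an invariant probability with absolutely continuous conditional measures on unstable leaves. A linear map $\lambda:\R^k\to\mathbb C$ is a \emph{resonance} if there is a distribution $u\neq0$, with wavefront set in the annihilator of $E^s\oplus E^0$, such that $u\circ\tau^A=e^{\lambda(A)}u$ for all $A$. These are the Ruelle--Taylor resonances of~\cite{BGHW}, except that time runs in the opposite direction there and in~\cite{BGW}.

\begin{thm}\label{t:2}
Suppose that the action is accessible and has an SRB measure $\mu$ of full support. For every subcone $\cC$ there exists $\gamma>0$ such that every resonance $\lambda\ne0$ satisfies $\operatorname{Re}\lambda(A)\le-\gamma|A|$ for all $A\in\cC$.
\end{thm}

A point fixed by an element of $\cW$ has a compact orbit $\mathcal O\cong\R^k/L(\mathcal O)$, see~\cite{BGW}. Let $m_{\mathcal O}$ be the Lebesgue measure of this torus, not normalized. For $A\in L(\mathcal O)$ let $\mathcal P_A$ be $D\tau^A$ on $E^u\oplus E^s$ at a point of $\mathcal O$.

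\begin{thm}\label{t:3}
Under the hypotheses of Theorem~\ref{t:2}, for every subcone $\cC$ there exists $\gamma>0$ such that, for $\chi\in C^1_c(\R^k)$, $\varphi\in C^1(M)$ and $A_0\to\infty$ in $\cC$,
\[
\sum_{\mathcal O}\sum_{A\in L(\mathcal O)}\frac{\chi(A-A_0)}{|\det(I-\mathcal P_A)|}\int\varphi\,dm_{\mathcal O}=\mu(\varphi)\int\chi+O(e^{-\gamma|A_0|}).
\]
\end{thm}

\begin{rem}
The proofs use compactness and give no explicit value of $\gamma$.
\end{rem}

\section{Applications}\label{s:app}

Every SRB measure $\mu$ of full support satisfies Assumption~\ref{a:G}, with $\mu^u$ the Riemannian volume $\vol^u$. Indeed the conditional densities of $\mu$ are proportional to
\[
\rho^u(z,\cdot)=\prod_{j\ge1}\frac{\Jac^uf(f^{-j}z)}{\Jac^uf(f^{-j}\,\cdot\,)},
\]
where $\Jac^u$ is the Jacobian along $E^u$ \cite[\S11.2]{BDV}. Each $\tau^t$ sends $\rho^u(z,\cdot)\vol^u$ to a multiple of $\rho^u(\tau^tz,\cdot)\vol^u$. By invariance there is therefore a unique measure $\mu^s$ on each stable leaf such that, in boxes,
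\[
\mu=\iint\tau^t_*\bigl(\rho^u(y,\cdot)\vol^u\bigr)\,d\mu^s(y)\,dt.
\]
Uniqueness shows that the Jacobian of $f$ for $\mu^s$ is $1/\Jac^uf$, and that the Jacobian of $y\mapsto[x,y]$ is bounded above and below. Full support gives (i). The rest of (iii) is the absolute continuity of stable holonomy. Such a measure exists if the action preserves a volume and, by \cite[Theorem~1]{BGW}, if it is positively transitive in the sense of that paper.

Condition (b) is automatic when $H^1(M;\R)=0$. This is because a non-zero closed invariant form is a non-zero constant on some generator of the action (Section~\ref{s:mix}), and so is not exact. All three theorems therefore hold for every volume preserving Anosov action on such a manifold. This includes the Anosov time changes of products studied in~\cite{Vin}, when the two flows preserve volume and their manifolds have first Betti number zero.

When $k=1$, Assumption~\ref{a:G} is the classical product structure of H\"older equilibrium states of transitive Anosov flows (see~\cite{Cl}). Theorem~\ref{t:1} then says that these mix exponentially unless $E^u\oplus E^s$ is integrable. For $C^\infty$ flows this reduces the Bowen--Ruelle conjecture to Plante's conjecture~\cite{Pl} that integrability occurs only for constant time suspensions. We do not address the latter.

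\section{From Cancellation to Mixing}\label{s:mix}

Assumption~\ref{a:G} is in force from now on. For $\xi\in(\R^k)^*$ we write $\xi\Delta$ for $\xi(\Delta)$. The proofs of the next two estimates are postponed.

\begin{prop}\label{p:low}
Suppose (b). There exists $C_1$ such that for all small $r$, all $p\in M$ and all unit $\xi$ there are $x\in W^u(p)$ and $y\in W^s(p)$, within distance $r$ of $p$, with $|\xi\Delta_p(x,y)|\ge r^{C_1}$.
\end{prop}

\begin{prop}\label{p:can}
Suppose (b). For each $p$ there are balls $X\subset W^u(p)$, $Y\subset W^s(p)$ about $p$ and $C,c>0$ such that the operator $L^2(X,\mu^u)\to L^2(Y,\mu^s)$ with kernel $e^{i\xi\Delta_p(x,y)}$ has norm at most $C|\xi|^{-c}$.
\end{prop}

Let $\alpha$ be the $\R^k$-valued one-form with kernel $E^u\oplus E^s$ which takes the value $A$ on the generator of $\tau^{tA}$. It is invariant and H\"older.

\begin{proof}[Proof of Theorem~\ref{t:1}, except (b)$\Rightarrow$(c)]
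Suppose that $\beta\ne0$ is smooth, closed and invariant. It vanishes on $E^u\oplus E^s$ by invariance, and is constant on generators by Cartan's formula. So $\beta=\xi\alpha$ with $\xi\neq0$. If $\tau^tp$ is accessible from $p$ then $\xi(t)$ is a period of $\beta$. There are only countably many periods, so (a) fails.

Let $b_1=\dim H^1(M;\R)$. By Dirichlet's theorem, for each $N$ there are an integer $1\le q\le N^{b_1}$ and a smooth closed form $\beta'=O(1/N)$ such that $q\beta+\beta'$ has integer periods. The function $w=\exp(2\pi i\int(q\beta+\beta'))$ satisfies $\norm w_{C^1}=O(N^{b_1})$ and
\[
w\circ\tau^A=e^{2\pi iq\xi(A)}w+O(|A|/N).
\]
Choosing $A$ bounded with $q\xi(A)=1/2$ gives $\mu(w)=O(1/N)$. Choosing $A=\sqrt N\,a$ then shows that (c) fails.

Now suppose (b). The set of $t$ such that $\tau^tp$ is accessible from $p$ is a subgroup of $\R^k$. Its path component at $0$ is a linear subspace~\cite{Ya}. This subspace contains the values of $\Delta_p$, so it is $\R^k$ by Proposition~\ref{p:low}. Hence every accessibility class contains the box at each of its points. Since $M$ is connected, (a) holds.
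\end{proof}

We assume (b) for the rest of the paper. Choose a Sobolev space $H^m(M)\subset C^1(M)$. Its inclusion in $L^2(\mu)$ is compact and injective, with dense range. Hence $L^2(\mu)$ has an orthonormal basis $(e_i)$, and there are $\lambda_i\to\infty$, such that the norm
\[
\norm\varphi_\theta^2=\sum_i\lambda_i^{2\theta}|\langle\varphi,e_i\rangle|^2
\]
is the Sobolev norm when $\theta=1$.

Take a finite smooth partition of unity, each element $\chi$ of which is supported very near the centre of a box as in Proposition~\ref{p:can}. In that box fix Lipschitz bump functions $g^u$ on $X$ and $g^s$ on $Y$ with integral one, and a smooth cutoff $g$ with $g(t-\Delta(x,y))=1$ on the support of $\chi$. Put
\begin{align*}
v_\varphi(x,t)&=\int\varphi(\Psi(x,y,t))\,g^s(y)\,d\mu^s(y),\\
w_\psi(y,t)&=g(t)\int\psi(\Psi(x,y,t+\Delta(x,y)))\,g^u(x)\,d\mu^u(x),\\
\mathcal B(\varphi,\psi)&=\sum_\chi\int\chi\,v_\varphi(x,t)\,\overline{w_\psi(y,t-\Delta(x,y))}\,d\mu.
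\end{align*}
The form $\mathcal B$ is bounded on $L^2(\mu)$. It equals $\langle\varphi,\psi\rangle$ if $\varphi$ is constant on stable plaques and $\psi$ is constant on unstable plaques.

\begin{lem}\label{l:smooth}
There exists $\theta\in(0,1)$ with $|\mathcal B(\varphi,\psi)|\le C\norm\varphi_{-\theta}\norm\psi_{-\theta}$.
\end{lem}

\begin{proof}
Consider one box. Let $\zeta$ be a Schwartz function on $\R^k$ with $\hat\zeta=1$ on the unit ball, and let $\zeta_b(t)=b^k\zeta(bt)$ for $b\ge1$. Split $w_\psi$ into $w_\psi*\zeta_b$ and a remainder whose frequencies in $t$ are at least $b$.

To treat the remainder, cut $X\times Y$ into $O(N^{d_u+d_s})$ products of diameter $1/N$, and on each of them freeze $(x,y)$ in $\chi\rho$. The error is $O(N^{-c})\norm\varphi_0\norm\psi_0$. On each product, Plancherel's theorem in $t$ and Proposition~\ref{p:can} give the bound $Cb^{-c}\norm\varphi_0\norm\psi_0$. Taking for $N$ a small power of $b$, the remainder contributes $O(b^{-c'})\norm\varphi_0\norm\psi_0$.

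The term with $w_\psi*\zeta_b$ has the form $\iint\mathcal K(z,z')\varphi(z)\overline{\psi(z')}\,d\mu\,d\mu$, where $\mathcal K$ has H\"older norm $O(b^{k+1})$. Suppose that $\varphi$ is spanned by basis vectors with $\lambda_i\asymp2^j$, and $\psi$ by those with $\lambda_i\asymp2^{j'}$. Mollification shows that $\varphi$ pairs with a function of unit H\"older norm to give $O(2^{-c''j})\norm\varphi_0$, and similarly for $\psi$. Thus
\[
|\mathcal B(\varphi,\psi)|\le C\bigl(b^{-c'}+b^{k+1}2^{-c''\max(j,j')}\bigr)\norm\varphi_0\norm\psi_0.
\]
For a suitable $b$ the bracket is $O(2^{-2\theta(j+j')})$ with $\theta>0$. Now sum over $j$ and $j'$.
\end{proof}

\begin{lem}\label{l:mixing}
If $A\to\infty$ in a subcone then $\varphi\circ\tau^A\to\mu(\varphi)$ weakly, for all $\varphi\in L^2(\mu)$.
\end{lem}

\begin{proof}
We use the argument of Babillot~\cite{Ba}. Let $U$ be a weak limit of the operators $\varphi\mapsto\varphi\circ\tau^A$. Functions in the range of $U$ are almost everywhere constant on stable plaques, and those in the range of $U^*$ on unstable plaques. The action is abelian, so $U$ is normal and the two ranges have the same closure. It suffices to show that the space $\mathcal I$ of functions with both properties consists of constants.

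On $\mathcal I$ the compact form $\mathcal B$ is the inner product. So $\mathcal I$ is finite dimensional and, being invariant, is spanned by functions $w\neq0$ with $w\circ\tau^t=e^{i\xi(t)}w$. In a box, $w=w_1(x)e^{i\xi(t)}=w_2(y)e^{i\xi(t-\Delta(x,y))}$ almost everywhere. Hence $|w|$ is locally constant, and so constant. Moreover the mixed differences
\begin{equation}\label{e:mixed}
\xi\Delta(x,y)-\xi\Delta(x',y)-\xi\Delta(x,y')+\xi\Delta(x',y')
\end{equation}
lie in $2\pi\mathbb Z$ almost everywhere, and by continuity they vanish identically. Taking $x'=y'=p$, Proposition~\ref{p:low} gives $\xi=0$. Then $w$ is constant.
\end{proof}

\begin{proof}[Proof of (b)$\Rightarrow$(c)]
Let $\kappa(A)$ be the supremum of the left side of (c) over $\norm\varphi_\theta,\norm\psi_\theta\le1$. This ball is compact in $L^2(\mu)$, so $\kappa(A)\to0$ as $A\to\infty$ in $\cC$. The form
\[
\langle\varphi\circ\tau^A,\psi\circ\tau^{-A}\rangle-\mathcal B(\varphi\circ\tau^A,\psi\circ\tau^{-A})
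\]
is bounded by $C\norm\varphi_0\norm\psi_0$. By contraction of plaques it is also bounded by $Ce^{-c|A|}\norm\varphi_1\norm\psi_1$. Interpolation gives the bound $Ce^{-c\theta|A|}\norm\varphi_\theta\norm\psi_\theta$. For functions of mean zero, $\norm{\varphi\circ\tau^{\pm A}}_{-\theta}\le\kappa(A)\norm\varphi_\theta$. Lemma~\ref{l:smooth} therefore gives
\[
\kappa(2A)\le C\kappa(A)^2+Ce^{-c\theta|A|},\qquad A\in\cC.
\]
Choose $R$ so that $C\kappa(A)\le\frac14$ and $C^2e^{-c\theta|A|/2}\le\frac14$ when $|A|\ge R$. Choose $0<\gamma\le c\theta/4$ with $e^{-2\gamma R}\ge\frac12$. The bound $C\kappa(A)\le\frac12e^{-\gamma|A|}$ holds for $R\le|A|\le2R$, and passes from $A$ to $2A$. So it holds whenever $|A|\ge R$. Mollification gives (c).
\end{proof}

\section{The Non-Integrability Estimate}\label{s:low}

Fix a small $r_0>0$. Given $z\in M$ and orthonormal frames of $E^u(z)$ and $E^s(z)$, the \emph{chart} at $z$ is
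\[
(u,t,v)\mapsto\tau^t\exp_z\bigl(\exp_z^{-1}(\exp^u_zu)+v\bigr),
\]
where $\exp^u$ is the exponential map of the unstable leaf. The charts form a compact family in the $C^\infty$ topology. In each of them the action translates $t$, and $W^u_{\rm loc}(z)=\{t=0,v=0\}$. The \emph{disc} of the chart is the part $D=\{|u|\le3r_0\}$ of this leaf.

A \emph{chain} is a sequence of charts such that $f^{-1}$ maps each disc into the previous one. In coordinates this gives maps $h_j:D\to D$ with $\norm{Dh_j}\le e^{-2}$. A \emph{cocycle} is a rule
\[
F_{j+1}=\mathsf C_j\cdot(F_j\circ h_j)
\]
for vector valued functions on $D$, where the matrix functions $\mathsf C_j^{\pm1}$ are uniformly bounded in every $C^K$. Let $\Lambda\ge2$ be twice a bound for their sup norms. It is important that $\Lambda$ does not depend on $K$. We write $J_z^K$ for the $K$-jet at $z$. The next lemma is the usual gain from Taylor's formula, as in Yomdin's work~\cite{Yo}.

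\begin{lem}\label{l:chain}
For every $z$ in the image of $h=h_0\circ\dots\circ h_{l-1}$,
\[
\norm{F_l}_{C^K}\le C_K\Lambda^l\bigl(|J_z^{K-1}F_0|+e^{-Kl}\norm{F_0}_{C^K}\bigr).
\]
\end{lem}

\begin{proof}
By the chain rule and induction on the order, the derivatives of $h$ of orders $1,\dots,K$ are $O_K(e^{-l})$. By Leibniz's rule, $F_l$ is the product of $F_0\circ h$ and a matrix of $C^K$ norm $O_K(l^K(\Lambda/2)^l)$. Subtract from $F_0$ its Taylor polynomial of degree $K-1$ at $z$. On the image of $h$ the $i$th derivative of the remainder is $O_K(e^{-(K-i)l})\norm{F_0}_{C^K}$. So its composition with $h$ has $C^K$ norm $O_K(e^{-Kl})\norm{F_0}_{C^K}$.
\end{proof}

Interpolating the $C^{K-1}$ norm, we find that for each large $K$ there are $l$ and $C$ with
\begin{equation}\label{e:LY}
\norm{F_{j+l}}_{C^K}\le\Lambda^{-6l}\norm{F_j}_{C^K}+C\norm{F_j}_{C^0}.
\end{equation}

\begin{lem}\label{l:dense}
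The only non-empty closed $\tau$-invariant union of unstable leaves is $M$. Consequently, for every $z$ and every non-empty open set $V$, there are $A\in\R^k$, $n_i\to\infty$ and $z_i\to z$ in $W^u(z)$ with $f^{n_i}\tau^Az_i\in V$.
\end{lem}

\begin{proof}
Let $\Omega$ be such a union. The local stable leaves of its points cover a neighbourhood of $\Omega$, and the $f$-recurrent points of this neighbourhood lie in $\Omega$. Recurrent points are dense because $\mu$ has full support. So $\Omega$ is open, and equals $M$. For the second claim take for $\Omega$ the closure of the set of limits of all sequences $f^{n_i}\tau^Az_i$ of the stated form.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:low}]
Suppose that the claim fails. Then there are sequences of unit covectors $\xi$, points $p$, radii $r\to0$ and exponents $B\to\infty$ such that the functions $t^s=\xi(t)$ and $t^u=\xi(t-\Delta)$ on the box at $p$ differ by at most $r^{B}$ on the ball of radius $r$ about $p$. We omit the index of the sequence and pass to subsequences freely.

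\emph{Approximation by closed forms.} Work in smooth coordinates. Let $\chi$ be a cutoff to the ball, equal to one on the ball of radius $r/2$, with $K$th derivatives $O_K(r^{-K})$. Every covector $\zeta$ has size at least $c|\zeta|$ on one of $E^s$, $E^0$, $E^u$ throughout the ball. Disintegrate Lebesgue measure along the corresponding foliation and integrate by parts, as in~\cite{HK}. The function $t^s$ is constant on stable plaques and affine on orbits. In the unstable case we first replace it by $t^u$, which is constant on unstable plaques. This gives
\[
|\widehat{\chi t^s}(\zeta)|\le C_K(r|\zeta|)^{-K}+Cr^{B}.
\]
Let $\tilde t$ be obtained from $\chi t^s$ by smoothly cutting off the frequencies above $r^{-\sqrt B}$. For each $K$ we eventually have $\norm{\tilde t}_{C^K}\le r^{-C_K'}$. Since $t^s$ is H\"older, $\tilde t$ differs from both $t^s$ and $t^u$ by $O(r^{c\sqrt B-1})$ on the ball of radius $r/2$. Interpolate between $C^0$ and $C^2$ along each of the three foliations. We obtain numbers $\eps$, with $\log\eps/\log r\to\infty$, such that
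\begin{equation}\label{e:closed}
|\xi\alpha-d\tilde t|\le\eps^2\quad\text{within distance $r/4$ of $p$}.
\end{equation}
For each $K$ we eventually have $\norm{d\tilde t}_{C^K}\le\eps^{-1/2}$. Let $Z$ be the space of covectors $\xi'$ for which $\xi'\alpha$ is $C^\infty$. Write $\xi=\xi'+\xi''$ with $\xi'\in Z$ and $\xi''\perp Z$.

\emph{The case $|\xi''|\ge\eps$.} Let $\xi''/|\xi''|\to\xi_\infty$. The form $F_0=(d\tilde t-\xi'\alpha)/|\xi''|$ has $C^K$ norm at most $\eps^{-2}$, and is within $\eps$ of $\xi''\alpha/|\xi''|$ on the ball in~\eqref{e:closed}. Push it forward along the chain centred at the points $f^jp$; this defines a cocycle. From a time $j_0=O(|\log r|)$ onwards the discs pull back into that ball, and so
\[
\bigl\lVert F_j-\xi''\alpha/|\xi''|\bigr\rVert_{C^0}\le C\Lambda^j\eps.
\]
This tends to zero for $j_0\le j\le j_1=\lfloor|\log\eps|/(2\log\Lambda)\rfloor$. Since $j_0=o(j_1)$, we have $\norm{F_{j_0}}_{C^K}\le\Lambda^{5j_1}$. By~\eqref{e:LY}, $\norm{F_{j_1}}_{C^K}$ is bounded. In the limit, $\xi_\infty\alpha$ is $C^{K-1}$ on some unstable disc.

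This form is invariant and bounded. Apply~\eqref{e:LY}, with $K-1$ in place of $K$, along the orbits given by Lemma~\ref{l:dense}. We get a uniform $C^{K-1}$ bound on the discs at a dense set of points, hence a uniform $C^{K-2}$ bound on all discs. As $K$ is arbitrary, $\xi_\infty\alpha$ is uniformly $C^\infty$ along unstable leaves. The same holds along stable leaves by symmetry, and along orbits by invariance. The integration by parts above now shows that its localized Fourier transform decays rapidly. So $\xi_\infty\in Z$, which is absurd.

\emph{The case $|\xi''|<\eps$.} Now $\xi'$ tends to a unit covector $\xi_\infty\in Z$. Interpolation in~\eqref{e:closed} gives $d(\xi'\alpha)=O(\eps^{1/4})$ within distance $r/8$ of $p$. Choose $j$ with $|\log r|=o(j)$ and $j=o(|\log\eps|)$. The image of that ball under $f^j$ contains an unstable ball of radius tending to infinity, on which the invariant form $d(\xi'\alpha)$ tends to zero. So $d(\xi_\infty\alpha)$ vanishes at every point of some unstable leaf. By invariance and Lemma~\ref{l:dense} it vanishes everywhere. This contradicts (b).
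\end{proof}

\section{The Regularity Estimate}\label{s:reg}

We first partition a leaf $W=W^u(y_0)$ in the manner of Christ~\cite{Ch}. For $j\ge0$ choose a maximal $r_0$-separated set $N_j\subset f^jW$, with $y_0\in N_0$. As the parent of $z\in N_{j+1}$ choose a point of $N_j$ nearest to $f^{-1}z$. Every point of $W$ is the limit of $f^{-j}z_j$ along some branch $(z_j)$ of this tree. Enumerate each $N_j$ and assign to each point its lexicographically first branch. The points whose branch passes through $z\in N_j$ form a \emph{cell} $P$ of \emph{level} $j$.

Since $f^{-1}$ contracts by $1/100$, the set $f^jP$ lies in the ball of radius $2r_0$ about $z$ and contains the ball of radius $r_0/4$. By Assumption~\ref{a:G} and bounded distortion, each child of $P$ has $\mu^u$-measure at least $p_0\mu^u(P)$, for a uniform $p_0>0$. We only use cells inside the level zero cell of $y_0$, and write $P_j(x)$ for the cell of level $j$ containing $x$. Each cell is given a chart at its point $z$, so that every branch is a chain.

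In a chart, the stable leaf through $(u,0,0)$ is a graph
\[
v\mapsto(u+S^1_u(v),S^2_u(v),v).
\]
Give weight $i$ to the Taylor coefficients of $S_u=(S^1_u,S^2_u)$ of order $i\ge1$. Fix $m$, and let the \emph{template} $\sigma(u)$ be the vector of all monomials in these coefficients of weight at most $m$, including the monomial $1$. It is uniformly H\"older in $u$ and depends continuously on the chart.

The templates along a chain follow a cocycle. To see this write $f$ in charts as $(f_1(u,v),t+f_2(u,v),f_3(u,v))$, where $f_2$ and $f_3$ vanish at $v=0$, and substitute the graph. In the first two components the coefficient of order $i$ in $v$ is a polynomial of weight at most $i$. In the third it has weight at most $i-1$, and the linear term is invertible. By induction on $i$ the inverse of the third series has the same property. Composing, the coefficient of order $i$ of the image graph has weight at most $i$, with coefficients smooth in $u$. So monomials of weight at most $m$ transform linearly, and $f^{-1}$ gives the inverse matrix. The same calculation applies to changes of chart and to every $\tau^A$.

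Let $\cG$ be the space of polynomials in $u$ of degree at most $m$, with values in the dual of the template space, and fix a norm $|\cdot|$ on it. In the chart at $y_0$ each $G\in\cG$ defines a real function $g=\langle G,\sigma\rangle$. Constants are of this form.

\begin{lem}\label{l:approx}
For every $B$ there is $m$ such that the following holds for large $n$. Let $P\subset W^u(y_0)$ be a cell of level $n$, let $|\xi|=1$, and let $y\in W^s(y_0)$ be within $2e^{-n}$ of $y_0$. Then there is a uniformly bounded $G_y\in\cG$, continuous in $y$, with $|\xi\Delta_{y_0}(\cdot,y)-g_y|\le e^{-Bn}$ on $P$.
\end{lem}

\begin{proof}
The leaf $W^u(y)$ is a uniformly smooth graph $(u,U^1(u),U^2(u))$, with $U^2=O(e^{-2cn})$ for some $c\in(0,1)$ independent of $m$. By interpolation $\norm{U^2}_{C^{m+1}}=O(e^{-cn})$. At the point $u$ we have
\[
\Delta=U^1(u+S^1_u(v))-S^2_u(v),\quad\text{where}\quad v=U^2(u+S^1_u(v)).
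\]
Solve the second equation by $m+1$ iterations, starting from $v=0$, and replace all four functions by their Taylor polynomials of degree $m$. The error is $O(e^{-c(m+1)n})$. In the resulting polynomial, a monomial of weight $i$ in the coefficients of $S_u$ is multiplied by at least $i$ coefficients of $U^2$. So the monomials of weight greater than $m$ can be dropped with the same error. Applying $\xi$ to what remains gives a pairing of $\sigma(u)$ with a uniformly smooth function of $u$. Since $P$ has diameter at most $e^{-n}$, this function can be replaced by its Taylor polynomial of degree $m$. Take $c(m+1)>B$.
\end{proof}

Write $\osc_Pg=\sup_Pg-\inf_Pg$. Given $B$ and $n$, define norms on $\cG$ by
\[
q_P(G)=\osc_Pg+e^{-Bn}|G|.
\]

\begin{prop}\label{p:reg}
There are $\vartheta\in(0,1)$ and $C_*$, depending only on $m$, with the following property. Given $B$, $T\ge2$ and $\eps>0$, there are $H\ge1$ and $c>0$ such that, for large $n$ and every $y\in M$, one can choose $y_0\in W^s(y)$ within $e^{-n}$ of $y$, and a family of \emph{regular} cells in $W^u(y_0)$, so that:
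\begin{enumerate}
\item[(i)] In each cell of level $n$, for $x$ outside a set of relative measure $e^{-cn}$, at most $\eps n$ of the cells $P_j(x)$ with $n\le j\le Tn$ are not regular.
\item[(ii)] If $P$ is regular and $P'\subset P$ is $l$ levels below it, then $\osc_{P'}g\le H\vartheta^lq_P(G)$ for all $G\in\cG$.
\item[(iii)] If $P'$ is also regular, then $q_P\le He^{C_*l}q_{P'}$.
\end{enumerate}
\end{prop}

The difficulty is that the components of $\sigma$ may satisfy smooth linear relations, so that $g$ is small while $G$ is not. We remove these relations by our choice of leaf. Let $d_K$ be the least rank of a $C^K$ subbundle containing $\sigma$ over some open piece of some unstable leaf. It is non-decreasing and bounded, so it equals a constant $d\ge1$ for $K\ge K_0$.

Fix a large $K>K_0$, to be specified, and a piece with a $C^K$ subbundle of rank $d$. Its images under the action also carry such subbundles. By Lemma~\ref{l:dense} they contain unstable balls of radius $4r_0$ with dense centres. Fix finitely many of these with sufficiently dense centres. After a small translation along orbits, one of them crosses $W^s_{\rm loc}(f^{-n}y)$ near its centre. Let $y_0$ be the image of the crossing point under $f^n$.

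Take the exterior product of a frame of the subbundle and transport it by the $d$th exterior power of the template cocycle. On the disc at $y_0$ we obtain a field $\omega$ of decomposable $d$-vectors with
\[
\sigma\wedge\omega=0,\qquad\norm\omega_{C^K}\le C_K\Lambda^{2n}\min|\omega|.
\]
Put $\hat G=(\iota_G\omega,\,e^{-Bn}G\otimes\omega)$, where $\iota$ denotes contraction and, in the second entry, $G$ is regarded as a constant vector of $\cG$. Let $\cS$ be the space of functions $(\hat G,s\omega)$ with $G\in\cG$ and $s\in\R$. Its dimension is $N=\dim\cG+1$, and we require $K>N+1$. We transport $\cS$ to the disc of each cell $P$ by exterior powers of the template cocycle, acting trivially on the factor $\cG$, and indicate this by a subscript $P$. Contracting $\sigma\wedge\omega=0$ with $G$ and transporting gives
\begin{equation}\label{e:g}
g\,\omega_P=\sigma\wedge(\iota_G\omega)_P.
\end{equation}
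On the disc at $y_0$, with $B'$ independent of $K$,
\begin{equation}\label{e:init}
\norm F_{C^K}\le C_Ke^{B'n}\min|F|\quad\text{for all }F\in\cS.
\end{equation}
Call $P$ \emph{$H$-tame} if $\norm{F_P}_{C^K}\le H\min_z|J^{K-1}_zF_P|$ for all $F\in\cS$. Call it \emph{$H$-regular} if
\[
\norm{F_P}_{C^K}\le H\min_z|J^N_zF_P|\ \text{ for all }F\in\cS,\qquad\norm{\omega_P}_{C^K}\le H\min|\omega_P|.
\]

\begin{lem}\label{l:tame}
Given $\eps>0$, there are $K$ and $H_0$ such that, for large $n$, every branch has at most $\eps n$ cells of level at most $Tn$ which are not $H_0$-tame.
\end{lem}

\begin{proof}
Let $\norm F_j$ be the $C^K$ norm at level $j$ of the branch, and let $V_j$ be the volume of its unit ball in $\cS$. Take $L$ large in terms of $K$ and put $\Gamma=\Lambda^{2L}$. By Lemma~\ref{l:chain},
\[
\norm F_{j+L}\le\Gamma\norm F_j,\qquad\norm F_{j+L}\le\Gamma\bigl(|J_z^{K-1}F_j|+e^{-KL}\norm F_j\bigr)
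\]
for all $z$ in the image of the disc of level $j+L$. Call $j$ bad if some $F\ne0$ has $\norm F_{j+L}\le2\Gamma e^{-KL}\norm F_j$. If $j$ is not bad then $\norm F_j\le e^{KL}|J_z^{K-1}F_j|$ for all $F$ and all such $z$. Jets are transported invertibly, so the cell of level $j+L$ is $H_0$-tame, with $H_0$ depending only on $K$ and $L$.

We always have $V_{j+L}\ge\Gamma^{-N}V_j$. If $j$ is bad, convexity improves this by a factor $c_Ne^{KL}\ge e^{KL/2}$. On the other hand, values of $F$ shrink by at most a factor $\Lambda$ in each step, so~\eqref{e:init} gives $V_j\le(C_Ke^{B'n}\Lambda^j)^NV_0$. Compare these bounds along each residue class modulo $L$. The number of bad $j\le Tn$ is at most
\[
2N(B'+3T\log\Lambda)\,n/K+O_{K,L}(1).
\]
Since $N$, $B'$ and $\Lambda$ do not depend on $K$, it suffices to take $K$ large.
\end{proof}

\begin{lem}\label{l:wr}
There are $L_1$ and $H_1$ such that every $H_0$-tame cell contains an $H_1$-regular cell $L_1$ levels below it.
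\end{lem}

\begin{proof}
We claim that, for a uniform $c>0$, every tame cell has a point $|z|\le r_0/8$ at which $|J_z^NF_P|\ge c\norm{F_P}_{C^K}$ for all $F$, and $|\omega_P(z)|\ge c\norm{\omega_P}_{C^K}$. These inequalities persist, with $c/2$, on a ball of fixed radius about $z$. So the lemma follows by taking a descendant which contains $z$.

If the claim fails, take a sequence of counterexamples and let Auerbach bases of the spaces $\cS_P$ converge in $C^{K-1}$. By tameness the limit space has dimension $N$, and none of its non-zero elements vanishes on an open set. In particular the limit of $\omega_P/\norm{\omega_P}_{C^K}$ is non-zero on a dense open set. To get a contradiction it is enough to show that $J_z^N$ is injective on the limit space for a dense set of $z$.

Let $\mathcal N_i(z)$ be the kernel of $J^i_z$, and let $\mathcal N_{-1}$ be the whole space. On a dense open set the dimensions of these kernels are locally constant. Suppose that $\mathcal N_{N-1}\ne0$ on a ball in this set. Then $\mathcal N_{i-1}=\mathcal N_i\neq0$ there, for some $0\le i\le N-1$. If $F(z)$ is a $C^1$ section of this bundle, differentiating $J_z^{i-1}(F(z))=0$ shows that the derivatives of $F(z)$ lie in the same bundle. So the bundle is constant, and its elements vanish on the ball. This is impossible.
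\end{proof}

\begin{lem}\label{l:comp}
For $H$-regular cells $P$ the norms
\[
\sup\nolimits_P|g|+e^{-Bn}|G|\qquad\text{and}\qquad\norm{\hat G_P}_{C^K}/\norm{\omega_P}_{C^K}
\]
are uniformly comparable. They bound, up to a constant, the H\"older norm of $g$ in the chart of $P$.
\end{lem}

\begin{proof}
Normalize $\norm{\omega_P}_{C^K}=1$. By~\eqref{e:g} the second norm bounds the H\"older norm of $g$, and hence the first norm. If the converse fails, there is a sequence of examples with $\norm{\hat G_P}_{C^K}=1$ for which the first norm tends to zero. Let the charts converge, and let $\omega_P\to\omega_\infty$ and $\hat G_P\to(\Theta,0)$ in $C^{K-1}$.

The field $\omega_\infty$ is decomposable and nowhere zero. It defines a $C^{K-1}$ subbundle $E$ of rank $d$ containing $\sigma$, and $\Theta$ is a section of $\bigwedge^{d-1}E$. Regularity gives $J_0^N\Theta\ne0$, while~\eqref{e:g} gives $\sigma\wedge\Theta=0$ for $|u|<r_0/4$. So on some open set $\{e\in E:e\wedge\Theta=0\}$ is a $C^{K-1}$ subbundle of rank $d-1$ containing $\sigma$. This contradicts $K-1\ge K_0$.
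\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:reg}]
Divide the levels from $n$ to $Tn$ into blocks of a large length $L_2$. Say that a block fails for $x$ if at least half of its cells $P_j(x)$ are $H_0$-tame but none is $H_1$-regular. Apply Lemma~\ref{l:wr} at successive tame levels at least $L_1$ apart. Given the earlier levels, a block fails with probability at most $(1-p_0^{L_1})^{L_2/(2L_1)-2}$, which we make smaller than $\eps/(2T)$. By Azuma's inequality at most $\eps n/L_2$ blocks fail, outside a set of relative measure $e^{-cn}$. By Lemma~\ref{l:tame}, at most $2\eps n/L_2$ blocks have fewer than half of their cells tame.

If a block contains an $H_1$-regular cell then all cells of the next block are $H_2$-regular, where $H_2$ depends on $H_1$, $K$ and $L_2$. We take the $H_2$-regular cells as the regular ones. This proves (i) with $4\eps$ in place of $\eps$, which suffices.

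Subtracting from $G$ a value of $g$ changes $|G|$ by $O(|G|)$. Subtract a value taken on $P$ and apply Lemma~\ref{l:comp}. This gives (ii), with $\vartheta$ determined by the H\"older exponent of $\sigma$.

For (iii), one step of the cocycle distorts $N$-jets by at most a factor $e^{C}$, where $C$ depends only on $m$. Regularity of the two cells therefore gives
\[
\norm{\hat G_P}_{C^K}\le C'H_2e^{Cl}\norm{\hat G_{P'}}_{C^K},\qquad\norm{\omega_{P'}}_{C^K}\le H_2\Lambda^l\norm{\omega_P}_{C^K}.
\]
Subtract from $G$ a value of $g$ on $P'$ and apply Lemma~\ref{l:comp} to both cells. We obtain (iii) with $C_*=C+\log\Lambda$.
\end{proof}

\section{The Cancellation Estimate}\label{s:can}

Fix $p$, and balls $X$ and $Y$ of radius much smaller than $r_0$. The results of Section~\ref{s:reg} also hold with the two foliations exchanged. We use this first, to show that few values of $y$ give the same phase.

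\begin{lem}\label{l:fro}
There is $c_1>0$ such that the following holds when $b=|\xi|$ is large. For every ball $P\subset W^u(p)$ of radius $b^{-c_1}$ near $X$ and every $y'\in Y$,
\[
\mu^s\bigl\{y\in Y:\osc_P\bigl(\xi\Delta(\cdot,y)-\xi\Delta(\cdot,y')\bigr)\le2\bigr\}\le b^{-c_1}.
\]
\end{lem}

\begin{proof}
Rescale $\xi$ to a unit covector. It is enough to find $B$ and $c>0$ such that, when $P$ has radius $e^{-n}$, the set $Y_0$ where the oscillation is at most $e^{-Bn}$ has measure $O(e^{-cn})$.

Apply Proposition~\ref{p:reg} to stable leaves, with $T=2$ and $\eps=1/2$. It gives $x_0$ within $e^{-n}$ of the centre of $P$, and cells in $W^s(x_0)$, which we carry to $W^s(p)$ by holonomy. A cell $Q$ of level at most $2n$ contains a ball of radius $e^{-Cn}$. By~\eqref{e:base} and Proposition~\ref{p:low}, some mixed difference~\eqref{e:mixed} over $P\times Q$ has size at least $e^{-C_2n}$. Here $C_2$ does not depend on $B$. Take $B=C_2+1$, and $m$ as in Lemma~\ref{l:approx}.

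Let $Q$ be a regular cell of level between $n$ and $2n$, and choose $x,x'\in P$ from such a mixed difference. By Lemma~\ref{l:approx}, $\xi\Delta(x,\cdot)-\xi\Delta(x',\cdot)$ is within $2e^{-Bn}$ of some $g$ on $Q$, with $|G|$ bounded. Thus $\osc_Qg\ge\frac12e^{-C_2n}$ and $q_Q(G)\le2\osc_Qg$. By Proposition~\ref{p:reg}(ii) there is a fixed $l$ such that $g$ oscillates by at most $\frac14\osc_Qg$ on each cell $l$ levels below $Q$. On two of these cells the values of $g$ are therefore at least $\frac13\osc_Qg$ apart. But $g$ oscillates by $O(e^{-Bn})$ on $Y_0\cap Q$, so one of the two misses $Y_0$.

Hence at each regular level a branch leaves $Y_0$ within $l$ steps with probability at least $p_0^l$. Together with Proposition~\ref{p:reg}(i) this gives the bound.
\end{proof}

Write $\mathbb E_P$ for the $\mu^u$-average over a cell $P$. Say that $P$ is \emph{$\eta$-flat} for a function $h$ if $\mathbb E_Ph\ne0$ and
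\[
|\mathbb E_P(h\psi)-\mathbb E_Ph\cdot\mathbb E_P\psi|\le\eta\,|\mathbb E_Ph|
\]
whenever $|\psi|\le1$ and, for all $l\ge0$, $\psi$ varies by at most $\vartheta^l$ on each cell $l$ levels below $P$.

\begin{lem}\label{l:flat}
Let $\eta,\eps>0$ and let $\delta>0$ be small enough. Suppose that $|h|\le1$ and $|\mathbb E_{P_*}h|\ge e^{-\delta n}$ for a cell $P_*$ of level $n$. Then, for $x$ in a subset of $P_*$ of relative measure at least $\frac12e^{-\delta n}$, at most $\eps n$ of the cells $P_j(x)$ with $n\le j\le Tn$ are not $\eta$-flat.
\end{lem}

\begin{proof}
Fix $s>0$ with $\vartheta e^s<1$. For $P'\subset P$ write $\pi(P'|P)=\mu^u(P')/\mu^u(P)$. Put
\[
\mathsf M(P)=\sup_{l\ge0}e^{-sl}\sum_{P'}\pi(P'|P)\,|\mathbb E_{P'}h|,
\]
where the sum is over the cells $l$ levels below $P$. Let $\overline{\mathsf M}(P)$ be the $\pi$-average of $\mathsf M$ over the children of $P$. Then
\begin{equation}\label{e:M}
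\mathsf M(P)\le\max\bigl(|\mathbb E_Ph|,\,e^{-s}\overline{\mathsf M}(P)\bigr)\le\overline{\mathsf M}(P)\le1.
\end{equation}
Let $\nu$ be the law of the random branch which starts at $P_*$ and passes from $P$ to its child $P'$ with probability $\pi(P'|P)\mathsf M(P')/\overline{\mathsf M}(P)$. Telescoping gives $\nu(P)\le e^{\delta n}\pi(P|P_*)$ for every cell.

Let $D(P)$ be the expected increment of $\log\mathsf M$ at $P$. It is the sum of $\log(\overline{\mathsf M}(P)/\mathsf M(P))$ and the relative entropy of the step with respect to $\pi$. Both terms are non-negative. Since $\mathsf M(P_*)\ge e^{-\delta n}$ and $\mathsf M\le1$, the expected sum of $D$ along the branch is at most $\delta n$.

Suppose that $D(P)\le\delta'<s$. Then $\mathsf M(P)=|\mathbb E_Ph|$ by~\eqref{e:M}. By Pinsker's inequality every child has $\mathsf M(P')=(1+o(1))\mathsf M(P)$ as $\delta'\to0$. Call $P$ calm if $D\le\delta'$ at $P$ and at all cells up to $L$ levels below it. From a cell which is not calm, the branch reaches a cell with $D>\delta'$ within $L$ steps with probability at least $(p_0/2)^L$. So the expected number of cells on the branch which are not calm is at most $(L+1)(2/p_0)^L\delta n/\delta'$. For small $\delta$, this number is at most $\eps n$ with $\nu$-probability at least $\frac12$.

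It remains to choose $L$ and $\delta'$ so that calm cells are flat. Let $P$ be calm, and let $\psi_l$ be the conditional expectation of $\psi$ on the cells $l$ levels below $P$. Then
\[
|\mathbb E_P(h(\psi_l-\psi_{l-1}))|\le\vartheta^{l-1}e^{sl}\,|\mathbb E_Ph|.
\]
For large $L$ the sum over $l>L$ is at most $\frac\eta2|\mathbb E_Ph|$. The cells $P'$ which are $L$ levels below $P$ have weights at least $p_0^L$ and satisfy $|\mathbb E_{P'}h|\le(1+o(1))|\mathbb E_Ph|$. The numbers $\mathbb E_{P'}h$ average to $\mathbb E_Ph$, so each of them is $(1+o(1))\mathbb E_Ph$. For small $\delta'$ this deals with $\psi_L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:can}]
The fourth power of the norm of an operator $\mathcal T$ is at most $\operatorname{tr}(\mathcal T^*\mathcal T)^2$. Here this trace is the integral over $x,x',y,y'$ of the exponential of $i$ times~\eqref{e:mixed}. Fixing $x'$ and $y'$, we see that it suffices to prove, for $|h|\le1$ and large $b=|\xi|$,
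\begin{equation}\label{e:goal}
\int_Y\Bigl|\int_Xe^{i\xi\Delta(x,y)}h(x)\,d\mu^u(x)\Bigr|\,d\mu^s(y)\le Cb^{-c}.
\end{equation}

\emph{Choice of constants.} Let $n=\lfloor R^{-1}\log b\rfloor$. We fix $R$ so large that $c_1R\ge d_s+2$, and that every cell of level at most $2n$, carried to $W^u(p)$ by holonomy, contains a ball of radius $b^{-c_1}$. Let $B=R+2$ and take $m$ from Lemma~\ref{l:approx}. Since $\sigma$ is H\"older, there is $T$ such that $q_P(G)\le1$ whenever $|G|=O(b)$ and $P$ has level at least $(T-1)n$. Choose $\eps<\frac12$ so that $4\eps(C_*+1)\dim\cG\le\frac13$, and so that there are at most $e^{n/3}$ sets of at most $\eps n$ levels in $[n,Tn]$. Proposition~\ref{p:reg} now gives $H$ and $c$. Put $L=2+\log(3H)$ and $\eta_1=e^{-C_*L}/(2H)$. Finally $\eta$, and then $\delta$, will be taken small.

Cut $Y$ into $O(e^{d_sn})$ sets $Q$ of diameter at most $e^{-n}$. For each $Q$ take $y_0$ from Proposition~\ref{p:reg} and move the inner integral to $W^u(y_0)$. By~\eqref{e:base} and Assumption~\ref{a:G}(iii) it keeps its form, up to a constant factor, with $\Delta_{y_0}$ in place of $\Delta$ and a new $h$. Fix a cell $P_*$ of level $n$. By Lemma~\ref{l:approx}, for $y\in Q$ the phase on $P_*$ is $g_y+O(e^{-2n})$, with $|G_y|=O(b)$. Put $h_y=he^{ig_y}$ and
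\[
E_0=\{y\in Q:|\mathbb E_{P_*}h_y|\ge e^{-\delta n}\}.
\]
We will show that $\mu^s(E_0)\le e^nb^{-c_1}$, which is at most $e^{-(d_s+1)n}$. Summing over $P_*$ and $Q$ then bounds the left side of~\eqref{e:goal} by $Ce^{-\delta n}$, as required.

\emph{A common branch.} Take $\delta<\min(c/2,1/4)$, and small enough for Lemma~\ref{l:flat}. Combine that lemma with Proposition~\ref{p:reg}(i) and Fubini's theorem, and apply the pigeonhole principle to the set of levels which are not flat. We find $x\in P_*$ and $E\subset E_0$, with $\mu^s(E)\ge e^{-2n/3}\mu^s(E_0)$, such that all but $2\eps n$ of the cells $P_j(x)$, $n\le j\le Tn$, are regular and $\eta$-flat for every $h_y$ with $y\in E$. Call these cells good.

\emph{A gap at good cells.} Let $P$ be good, let $y,y'\in E$ and put $G=G_{y'}-G_y$. We claim that
\begin{equation}\label{e:gap}
q_P(G)\le1\quad\Longrightarrow\quad q_P(G)\le\eta_1.
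\end{equation}
By Proposition~\ref{p:reg}(ii) we may use $H^{-1}e^{\pm ig}$ in the definition of flatness. This gives
\[
|\mathbb E_Ph_{y'}|\le(|\mathbb E_Pe^{ig}|+H\eta)\,|\mathbb E_Ph_y|,
\]
and the same with $y$ and $y'$ exchanged. Hence $|\mathbb E_Pe^{ig}|\ge1-H\eta$. Suppose that $\osc_Pg\ge\eta_1/2$. By Proposition~\ref{p:reg}(ii) again, there are two cells a bounded number of levels below $P$ on which the values of $g$ differ by between $\eta_1/4$ and $1$. Then $1-|\mathbb E_Pe^{ig}|$ is bounded below independently of $\eta$, which is impossible for small $\eta$. Since $e^{-Bn}|G|\to0$, this proves~\eqref{e:gap}.

\emph{Counting.} By~\eqref{e:gap}, the condition $q_P(G_y-G_{y'})\le1$ defines an equivalence relation on $E$ for each good cell $P$. At the last good cell there is only one class, by the choice of $T$. Let $P\supset P'$ be successive good cells, $l$ levels apart. By Proposition~\ref{p:reg}(iii), a class for $P'$ has $q_P$-diameter at most $\eta_1He^{C_*l}$. If $l\le L$ it lies in a single class for $P$. If $l>L$, comparison of volumes in $\cG$ shows that it meets at most
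\[
(3He^{C_*l})^{\dim\cG}\le e^{(C_*+1)l\dim\cG}
\]
classes. The gaps with $l>L$ have total length at most $4\eps n$. So there are at most $e^{n/3}$ classes at the first good cell. This cell has level at most $2n$, and Lemma~\ref{l:fro} shows that each of its classes has measure at most $b^{-c_1}$. Thus $\mu^s(E)\le e^{n/3}b^{-c_1}$, and the bound on $\mu^s(E_0)$ follows.
\end{proof}

This completes the proof of Theorem~\ref{t:1}.

\section{Resonances and Periodic Tori}\label{s:gap}

Let $\mu$ be as in Theorem~\ref{t:2}. By Section~\ref{s:app}, Theorem~\ref{t:1}(c) applies. We first deduce that, for $A$ in a subcone and some $\gamma>0$,
\begin{equation}\label{e:leb}
\Bigl|\int\varphi\circ\tau^A\cdot\psi\,d\!\vol-\mu(\varphi)\int\psi\,d\!\vol\Bigr|\le Ce^{-\gamma|A|}\norm\varphi_{C^1}\norm\psi_{C^1}.
\end{equation}
By disintegration it is enough to prove this with $\psi\vol$ replaced by a compactly supported $C^1$ density $\varrho$ on a small unstable disc. In the box about the disc consider the observable $\varrho(x)g^s(y)\zeta_\eps(t)/\rho(x,y)$, where $\zeta_\eps$ is a bump function of width $\eps$ and integral one. Its H\"older norm is $O(\eps^{-k-1})$ and its mean is $\int\varrho$. Its $\mu$-integral against $\varphi\circ\tau^A$ differs from $\int\varphi\circ\tau^A\cdot\varrho$ by $O(\eps+e^{-c|A|})\norm\varphi_{C^1}$. Apply Theorem~\ref{t:1}(c), with $\eps$ a small power of $e^{-|A|}$.

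\begin{proof}[Proof of Theorem~\ref{t:2}]
Let $u$ be a distribution associated to the resonance $\lambda$. Cut it into pieces supported in small coordinate patches. In each patch smoothly remove the frequencies above $1/\eps$, and multiply by a cutoff equal to one near the support of the piece. The sum $u_\eps$ tends to $u$, and $\norm{u_\eps}_{C^1}\le C\eps^{-N}$ for some $N\ge1$.

Call a measure standard if it has a compactly supported density of $C^K$ norm at most one on a small unstable disc. The Fourier transform of a piece of $u$ grows polynomially, and decays rapidly outside a narrow cone about the annihilator of $E^s\oplus E^0$. Inside that cone the Fourier transform of a localized standard measure is $O(|\zeta|^{-K})$. So for large $K$, every standard measure integrates $u_\eps-u_{\eps'}$ to $O(\eps^N)$, uniformly in $\eps'<\eps$.

Fix $A\in\cC\setminus\{0\}$ and a smooth $\psi$ with $\int\psi\,d\!\vol=0$. By smooth disintegration and bounded distortion, $\tau^{nA}_*(\psi\vol)$ is a superposition of standard measures whose total weight is bounded in $n$. Letting $\eps'\to0$ and using~\eqref{e:leb},
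\[
e^{n\lambda(A)}\langle u,\psi\vol\rangle=\int u_\eps\circ\tau^{nA}\cdot\psi\,d\!\vol+O(\eps^N)=O(\eps^{-N}e^{-\gamma n|A|}+\eps^N).
\]
Choose $\eps^N=e^{-\gamma n|A|/2}$. If $\operatorname{Re}\lambda(A)>-\gamma|A|/2$, it follows that $\langle u,\psi\vol\rangle=0$ for all such $\psi$. Then $u$ is constant and $\lambda=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:3}]
We use Margulis's method of counting by mixing~\cite{Ma}. We may assume that $\varphi$ is supported near the centre of a chart, with coordinates $z=(w,t)$, where $w=(u,v)$. Let $\zeta_\eps\ge0$ be a bump function in these coordinates, of width $\eps$ and integral one, and put
\[
I_\eps=\iint\chi(A-A_0)\,\varphi(z)\,\zeta_\eps(\tau^Az-z)\,dz\,dA.
\]
Write $\zeta_\eps$ as a Fourier integral and apply~\eqref{e:leb} on a slightly larger subcone. This gives
\begin{equation}\label{e:I}
I_\eps=\mu(\varphi)\int\chi+O(\eps+\eps^{-C}e^{-\gamma|A_0|}).
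\end{equation}

The pairs $(w,A)$, with $A$ near $A_0$, for which $\tau^A(w,0)$ is a point $(w',0)$ of the chart form a manifold $\mathcal R$ with local coordinate $w$. Since $\tau^{A+s}(w,t)=(w',t+s)$,
\[
I_\eps=\int_{\mathcal R}\iint\chi(A+s-A_0)\,\varphi(w,t)\,\zeta_\eps(w'-w,s)\,ds\,dt\,dw.
\]
The derivative of $w\mapsto w'$ respects the projected hyperbolic splitting. So where $e=w'-w$ has size $O(\eps)$, the derivative of $w\mapsto e$ has a bounded inverse, and its determinant has modulus $(1+O(\eps_1))\Jac^u\tau^A(w,0)$. Here $\eps_1=\eps^c+e^{-c|A_0|}$. Invariance of $\alpha$ gives $dA=\alpha(dw')-\alpha(dw)$. Thus $w$, $w'$ and $A$ are locally Lipschitz functions of $e$, with a uniform constant.

Consequently paths in the ball $\{|e|<\eps\}$ lift to $\mathcal R$. Each component of its preimage which contributes to $I_\eps$ maps diffeomorphically onto the ball, and contains exactly one pair $(w_*,A_*)$ with $\tau^{A_*}(w_*,0)=(w_*,0)$. On this component $w$, $w'$ and $A$ vary by $O(\eps)$. After translations of size $O(\eps)$ along orbits, any two of its orbit segments are joined by a stable and an unstable arc whose lengths stay $O(\eps)$. By bounded distortion, $\Jac^u\tau^A$ varies on the component by a factor $1+O(\eps^c)$. Changing variables from $w$ to $e$, the component contributes
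\[
|\det(I-\mathcal P_{A_*})|^{-1}\Bigl(\chi(A_*-A_0)\int\varphi(w_*,t)\,dt+O(\eps_1)\Bigr).
\]
The main terms add up to the sum in the theorem. The weights $|\det(I-\mathcal P_{A_*})|^{-1}$ which occur have a bounded sum. To see this, apply the same calculation and~\eqref{e:I} to non-negative functions equal to one near the supports of $\chi$ and $\varphi$. Taking for $\eps$ a small power of $e^{-|A_0|}$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} M.~Babillot. On the mixing property for hyperbolic systems. \emph{Israel J. Math.} 129, 2002.

\bibitem{BDV} C.~Bonatti, L.~D\'iaz and M.~Viana. \emph{Dynamics Beyond Uniform Hyperbolicity}. Springer, 2005.

\bibitem{BW} O.~Butterley and K.~War. Open sets of exponentially mixing Anosov flows. \emph{J. Eur. Math. Soc.} 22, 2020.

\bibitem{CRH} P.~Carrasco and F.~Rodriguez Hertz. Equilibrium states for center isometries. arXiv:2103.07323.

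\bibitem{Ch} M.~Christ. A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral. \emph{Colloq. Math.} 60/61, 1990.

\bibitem{Cl} V.~Climenhaga. SRB and equilibrium measures via dimension theory. arXiv:2009.09260.

\bibitem{DL} N.-T.~Dang and J.~Li. Equidistribution and counting of periodic flat tori. Preprint, 2022.

\bibitem{D} D.~Dolgopyat. On decay of correlations in Anosov flows. \emph{Ann. of Math.} 147, 1998.

\bibitem{DJ} S.~Dyatlov and L.~Jin. Dolgopyat's method and the fractal uncertainty principle. \emph{Anal. PDE} 11, 2018.

\bibitem{BGHW} Y.~Guedes Bonthonneau, C.~Guillarmou, J.~Hilgert and T.~Weich. Ruelle--Taylor resonances of Anosov actions. \emph{J. Eur. Math. Soc.} 27, 2025.

\bibitem{BGW} Y.~Guedes Bonthonneau, C.~Guillarmou and T.~Weich. SRB measures for Anosov actions. arXiv:2103.12127.

\bibitem{HK} S.~Hurder and A.~Katok. Differentiability, rigidity and Godbillon--Vey classes for Anosov flows. \emph{Publ. Math. IH\'ES} 72, 1990.

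\bibitem{KS} A.~Katok and R.~Spatzier. First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity. \emph{Publ. Math. IH\'ES} 79, 1994.

\bibitem{Kh} O.~Khalil. Exponential mixing via additive combinatorics. \emph{J. Amer. Math. Soc.} 39, 2026.

\bibitem{Li} C.~Liverani. On contact Anosov flows. \emph{Ann. of Math.} 159, 2004.

\bibitem{Ma} G.~Margulis. \emph{On Some Aspects of the Theory of Anosov Systems}. Springer, 2004.

\bibitem{Pe} Y.~Pesin. \emph{Lectures on Partial Hyperbolicity and Stable Ergodicity}. European Mathematical Society, 2004.

\bibitem{Pl} J.~Plante. Anosov flows. \emph{Amer. J. Math.} 94, 1972.

\bibitem{St} L.~Stoyanov. Gibbs measures for contact Anosov flows are all exponentially mixing. arXiv:2501.02537.

\bibitem{TZ} M.~Tsujii and Z.~Zhang. Smooth mixing Anosov flows in dimension three are exponentially mixing. \emph{Ann. of Math.} 197, 2023.

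\bibitem{Vin} K.~Vinhage. Instability for rank one factors of product actions. Preprint, 2022.

\bibitem{Wu} W.~Wu. Exponential mixing of frame flows in negative curvature. arXiv:2612.32366.

\bibitem{Ya} H.~Yamabe. On an arcwise connected subgroup of a Lie group. \emph{Osaka Math. J.} 2, 1950.

\bibitem{Yo} Y.~Yomdin. Volume growth and entropy. \emph{Israel J. Math.} 57, 1987.

\end{thebibliography}
\end{document}
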